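\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[bookmarks=false]{hyperref}

\numberwithin{equation}{section}
{\theoremstyle{definition}\newtheorem{definition}{Definition}[section]}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\M}{\operatorname{M}}
\newcommand{\rL}{\mathord{\mathrm{L}}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\id}{\mathord{\operatorname{id}}}
\newcommand{\op}{^{\mathrm{op}}}
\newcommand{\tens}{\mathbin{\overline{\otimes}}}
\newcommand{\act}{\curvearrowright}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
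\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}

\begin{document}

\title{\boldmath\textbf{A II$_1$ factor without Cartan subalgebras\\ whose tensor square has one}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We prove that the existence of a Cartan subalgebra does not pass from a tensor product of II$_1$ factors to its tensor factors. We construct a full II$_1$ factor $M$ that has no Cartan subalgebra, although $M\tens R$ has one, where $R$ is the hyperfinite II$_1$ factor. Moreover, the $k$-th tensor power of $M$ has a Cartan subalgebra if and only if $k$ is even. The factor $M$ belongs to an uncountable family for which we determine exactly which finite tensor products have a Cartan subalgebra.
\end{abstract}

\section{Introduction and main result}

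A von Neumann subalgebra $A$ of a II$_1$ factor $M$ is \emph{regular} if the group $\cN_M(A)$ of unitaries normalizing $A$ generates $M$. It is a \emph{Cartan subalgebra} if it is regular and maximal abelian. By \cite{FM77}, a separable II$_1$ factor has a Cartan subalgebra precisely when it arises from a countable probability measure preserving (p.m.p.) equivalence relation and a scalar $2$-cocycle. So the existence of a Cartan subalgebra tells us whether a given factor comes from ergodic theory.

The first separable II$_1$ factors without Cartan subalgebras were found by Voiculescu \cite{Vo95}: they are the free group factors $\rL\F_n$. Ozawa and Popa \cite{OP07} showed that $\rL\F_n\tens N$ still has no Cartan subalgebra when $N$ has the complete metric approximation property, and Popa and Vaes \cite{PV11} proved the same for every II$_1$ factor $N$. Many other examples are known by now, including all free products of II$_1$ factors \cite{Io12}.

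The tensor product of two Cartan subalgebras is again a Cartan subalgebra. The results of \cite{OP07}, \cite{PV11} are instances of the converse, and they lead to the following basic question.

\begin{quote}
\emph{If $M\tens N$ has a Cartan subalgebra, must $M$ have one?}
\end{quote}

It has been known since the work of Connes and Jones \cite{CJ82} that an individual Cartan subalgebra need not be compatible with a given tensor product decomposition. Further non-uniqueness phenomena appear in \cite{SV11} and \cite{Sp17}. These results do not decide the question. To the best of our knowledge it was open even when $N$ is the hyperfinite II$_1$ factor $R$, and when $N=M$. In this paper we show that the answer is negative in both cases.

Our method has parallels in the W$^*$-superrigidity theorems of \cite{IPV10}, \cite{BV12} and \cite{Be14}. In \cite{Be14}, an unknown decomposition of a crossed product is identified in three stages. A dichotomy for normalizers pushes a regular amenable subalgebra into the amenable base. Spectral gap then rigidifies its position. Finally, a discrete structure is read off from the comultiplication associated with the unknown decomposition. As pointed out in \cite{KV15}, an arbitrary Cartan subalgebra comes with no comultiplication, and this is the obstacle to using the scheme for general Cartan subalgebras. Our examples have a coaction built into the factor itself, in such a way that every Cartan subalgebra has to be compatible with it.

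Recall that a II$_1$ factor is \emph{full} if all its bounded central sequences are trivial. We denote by $\triangle$ the symmetric difference of sets. Our main theorem is the following.

\begin{theorem}\label{thm.main}
There is a family of full II$_1$ factors $M_J$ with separable predual, indexed by the infinite subsets $J\subset\N$, with the following properties.
\begin{enumerate}
\item For all $k\ge 1$ and all infinite sets $J_1,\dots,J_k$, the factor $M_{J_1}\tens\cdots\tens M_{J_k}$ has a Cartan subalgebra if and only if $J_1\triangle\cdots\triangle J_k$ is finite. In particular, no $M_J$ has a Cartan subalgebra.
\item For every $J$, the factor $M_J\tens R$ has a Cartan subalgebra.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor.main}
\begin{enumerate}
\item There are continuum many full II$_1$ factors $M$, pairwise not stably isomorphic, such that $M\tens R$ has a Cartan subalgebra and such that the $k$-th tensor power of $M$ has a Cartan subalgebra if and only if $k$ is even.
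\item For every $n\ge 2$ there are $n$ full II$_1$ factors whose tensor product has a Cartan subalgebra, while the tensor product of any non-empty proper subfamily has none.
\end{enumerate}
\end{corollary}

The non-existence statements concern all Cartan subalgebras. On the other hand, we do not claim that the Cartan subalgebras we construct are of group measure space type, and we leave open whether the tensor products can be chosen to be group measure space factors.

\subsection*{Structure of the proof}

We start from an ergodic action $\sigma$ of a profinite group $K$ on $R$. It has an associated coaction
$$\Delta:R\to\rL^\infty(K)\tens R,\qquad \Delta(r)(k)=\sigma_k(r),$$
which plays the role of the comultiplication. Our factors have the form $M=(\rL^\infty(X)\tens R)\rtimes\F_3$, where $X=K^{\F_3}$ carries the Bernoulli action. Two generators of $\F_3$ act trivially on $R$, and the third acts on $R$ by $\Delta$.

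Write $\sim$ for unitary conjugacy. If $M$, or a tensor product of such factors, has a Cartan subalgebra, we find one that is a direct integral of Cartan subalgebras $A_x\subset R$. We then find a Cartan subalgebra $B\subset R$ such that
\begin{equation}\label{eq.scheme}
A_x\sim B\ \text{ for a.e. }x\in X,\qquad\text{and}\qquad \sigma_k(B)\sim B\ \text{ for all }k\in K.
\end{equation}
The first statement comes from spectral gap and the second from the coaction. Conversely, every $B$ with the second property gives a Cartan subalgebra of $M$.

This reduces the problem to finite groups. We take $K=\prod_iF_i$ and $R=\overline{\bigotimes}_i\,\M_{d_i}(\C)$. The group $F_i$ acts on $\M_{d_i}(\C)$ and preserves no maximal abelian subalgebra. However, $F_i\times F_i$ preserves a copy of $\ell^\infty(F_i)$ in $\M_{d_i}(\C)\otimes\M_{d_i}(\C)$, on which it acts by left-right multiplication. This gives the Cartan subalgebras in Theorem \ref{thm.main}. The main work is to show that the finite-dimensional obstruction survives in the infinite tensor product, where $B$ is arbitrary and is only invariant up to inner automorphisms.

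Section \ref{sec.prelim} collects the results we quote. The finite groups are studied in Section \ref{sec.finite}, and the passage to infinite tensor products is made in Section \ref{sec.compact}. We prove \eqref{eq.scheme} in Section \ref{sec.crossed} and conclude in Section \ref{sec.proof}.

\section{Preliminaries}\label{sec.prelim}

All tracial von Neumann algebras are assumed to have separable predual.

\subsection{Intertwining-by-bimodules}

Let $P,Q$ be von Neumann subalgebras of a tracial von Neumann algebra $(M,\tau)$. Let $\langle M,e_Q\rangle$ be the basic construction, with its trace $\Tr$. By \cite[Theorem 2.1 and Corollary 2.3]{Po03}, the following conditions are equivalent, and we write $P\prec Q$ when they hold.
\begin{itemize}
\item $\rL^2(M)$ contains a non-zero $P$-$Q$-subbimodule that is finitely generated over $Q$.
\item $\rL^2(\langle M,e_Q\rangle)$ contains a non-zero $P$-central vector.
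\item There are projections $p\in P$, $q\in Q$, a normal unital $*$-homomorphism $\psi:pPp\to qQq$ and a non-zero partial isometry $v\in pMq$ with $xv=v\psi(x)$ for all $x\in pPp$.
\item No sequence $u_n\in\cU(P)$ satisfies $\norm{E_Q(xu_ny)}_2\to0$ for all $x,y\in M$.
\end{itemize}
We write $P\prec^fQ$ if $Pp\prec Q$ for every non-zero projection $p\in P'\cap M$. We use the following standard facts.
\begin{itemize}
\item[(a)] If $A,B$ are Cartan subalgebras of a II$_1$ factor and $A\prec B$, then $A\sim B$ \cite[Theorem A.1]{Po01}.
\item[(b)] If $P\prec Q$, then $Q'\cap M\prec P'\cap M$ \cite[Lemma 3.5]{Va07}.
\item[(c)] If $A$ is maximal abelian in a finite von Neumann algebra $Q$, then every projection of $Q$ is equivalent to a projection of $A$ \cite{Ka84}.
\item[(d)] A Cartan subalgebra $A\subset M$ is regular in every intermediate von Neumann algebra \cite{Dy63}. For a non-zero projection $p\in A$, the algebra $Ap$ is a Cartan subalgebra of $pMp$. The existence of a Cartan subalgebra passes to amplifications.
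\end{itemize}

\subsection{Normalizers in crossed products}

The following is a special case of the dichotomy of Popa and Vaes. The other alternative in their theorem, that $M$ is amenable relative to $N$, is excluded because $\Gamma$ is non-amenable.

\begin{theorem}[{\cite[Theorem 1.6]{PV11}}]\label{thm.PV}
Let $\Gamma$ be a non-abelian free group and $\Gamma\act N$ a trace-preserving action. Every regular abelian von Neumann subalgebra $A$ of $M=N\rtimes\Gamma$ satisfies $A\prec N$.
\end{theorem}

As in \cite[Section 6]{Be14}, we apply this to one direct factor at a time.

\begin{lemma}\label{lem.product}
Let $\Gamma=\Gamma_1\times\cdots\times\Gamma_k$ be a product of non-abelian free groups and $\Gamma\act N$ a trace-preserving action such that $M=N\rtimes\Gamma$ is a factor. Every Cartan subalgebra $A\subset M$ satisfies $A\prec N$.
\end{lemma}

\begin{proof}
For each $j$, write $M=N_j\rtimes\Gamma_j$, where $N_j$ is the crossed product of $N$ by the other direct factors. Theorem \ref{thm.PV} gives $A\prec N_j$. Since $A$ is regular in a factor, $A\prec^fN_j$ by \cite[Lemma 2.4]{DHI16}. By \cite[Lemma 2.5]{Va10}, there is then a finite set $S_j\subset\Gamma_j$ such that
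$$\norm{u-P_j(u)}_2\le \frac1{2k}\quad\text{for all }u\in\cU(A),$$
where $P_j$ is the orthogonal projection onto the closed span of the spaces $Nu_g$ with $g_j\in S_j$. The projections $P_j$ commute. With $S=S_1\times\cdots\times S_k$, we get $\sum_{g\in S}\norm{E_N(uu_g^*)}_2^2\ge1/4$ for all $u\in\cU(A)$. Hence $A\prec N$.
\end{proof}

\subsection{Spectral gap}

A p.m.p.\ action $\Gamma_0\act(X,\mu)$ has \emph{spectral gap} if there are a finite set $S\subset\Gamma_0$ and $\kappa>0$ such that
\begin{equation}\label{eq.gap}
\iint\norm{\zeta(x)-\zeta(y)}^2\,d\mu(x)\,d\mu(y)\le\kappa\sum_{g\in S}\int\norm{\zeta(gx)-\zeta(x)}^2\,d\mu(x)
\end{equation}
for all $\zeta\in\rL^2(X)$. Summing over coordinates, the same inequality holds for functions with values in a separable Hilbert space. Bernoulli actions of non-amenable groups have spectral gap. If finitely many actions $\Gamma_j\act X_j$ have spectral gap, then so does $\prod_j\Gamma_j\act\prod_jX_j$.

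\section{Error bases and the left-right subalgebra}\label{sec.finite}

The following notion is due to Knill \cite{Kn96}, who speaks of nice error bases.

\begin{definition}
An \emph{error basis} $(G,D)$ consists of a finite group $G$, a matrix algebra $D\cong\M_n(\C)$ and unitaries $(U_g)_{g\in G}$ in $D$ such that $U_1=1$, $U_gU_h\in\T U_{gh}$, and the $U_g$ form an orthonormal basis of $D$ for the normalized trace.

A subgroup $H<G$ is \emph{isotropic} if there is a map $\chi:H\to\T$ such that $h\mapsto\overline{\chi(h)}U_h$ is a group homomorphism. It is \emph{Lagrangian} if moreover $\abs{H}=n$.
\end{definition}

We have $\abs{G}=n^2$, and the action $g\mapsto\Ad U_g$ on $D$ is ergodic. If $H$ is isotropic, then
\begin{equation}\label{eq.proj}
\frac1{\abs{H}}\sum_{h\in H}\overline{\chi(h)}\,U_h
\end{equation}
is a projection of normalized trace $1/\abs{H}$. Its rank is therefore $n/\abs{H}$, and $H$ is Lagrangian exactly when this rank is one. Tensor products of error bases are error bases for the product group.

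We now describe the error bases that we use. They are modelled on the non-monomial example in dimension $165=5\cdot11\cdot3$ of Klappenecker and R\"otteler \cite{KR05}.

Fix distinct odd primes $p,q,r$ such that $r$ divides $p+1$ and $q+1$, and put $d=pqr$. Let $E_p$ be the field with $p^2$ elements and write $\bar x=x^p$. Choose $\iota\ne0$ with $\bar\iota=-\iota$. Then
$$[x,x']=\iota^{-1}(x\,\overline{x'}-\bar x\,x')$$
is a non-degenerate alternating form on $E_p$ with values in $\Z/p\Z$. Multiplication by $\lambda\in E_p$ multiplies this form by $\lambda\bar\lambda$, and $x\mapsto\bar x$ multiplies it by $-1$. Fix $\alpha\in E_p^\times$ of order $r$. We have $\alpha\bar\alpha=\alpha^{p+1}=1$. Since $r$ does not divide $p-1$, the element $\alpha$ generates $E_p$ as a field. Define $E_q$, its form, and $\beta\in E_q^\times$ in the same way.

Put $E=E_p\times E_q$ and $T=(\Z/r\Z)^2$. Let $T$ act on $E$ by $(a,b)\cdot(x,y)=(\alpha^ax,\beta^by)$, and put $F=E\rtimes T$. Consider the bicharacters
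\begin{align*}
\omega_E((x,y),(x',y'))&=\exp\bigl(2\pi i\,([x,x']/p+[y,y']/q)\bigr),\\
\omega_T((a,b),(a',b'))&=\exp\bigl(2\pi i\,(ab'-a'b)/r\bigr).
\end{align*}
Since $\omega_E$ is $T$-invariant, the formula
$$\omega((e,t),(e',t'))=\omega_E(e,t\cdot e')\,\omega_T(t,t')$$
defines a $2$-cocycle on $F$. Let $D$ be the twisted group algebra, spanned by unitaries $(U_g)_{g\in F}$ with $U_gU_h=\omega(g,h)U_{gh}$.

\begin{lemma}\label{lem.matrix}
We have $D\cong\M_d(\C)$. Thus $(F,D)$ is an error basis.
\end{lemma}

\begin{proof}
Let $D_p$ be the span of the $U_x$, $x\in E_p$. We have $U_xU_{x'}U_x^*=\exp(4\pi i[x,x']/p)\,U_{x'}$ and $p$ is odd. So $D_p$ has trivial center, and $D_p\cong\M_p(\C)$. Similarly we get $D_q\cong\M_q(\C)$, and it commutes with $D_p$.

The automorphism $U_x\mapsto U_{\alpha x}$ of $D_p$ is implemented by a unitary $W_1\in D_p$ with $W_1^r=1$. Choose $W_2\in D_q$ in the same way for $\beta$. We have $U_tU_eU_t^*=U_{t\cdot e}$ for $t\in T$ and $e\in E$. So the unitaries $U'_{(a,b)}=W_1^{-a}W_2^{-b}U_{(a,b)}$ commute with $D_p$ and $D_q$. They satisfy $U'_tU'_{t'}=\omega_T(t,t')U'_{t+t'}$, hence span a copy of $\M_r(\C)$. These three commuting matrix algebras generate $D$.
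\end{proof}

\begin{lemma}\label{lem.left-right}
There is a maximal abelian subalgebra $C\subset D\otimes D$ that is normalized by $U_g\otimes U_h$ for all $g,h\in F$.
\end{lemma}

\begin{proof}
The norm map of a finite field extension is surjective, so we can take $\lambda\in E_p$ with $\lambda\bar\lambda=-1$. Since $\bar\beta=\beta^{-1}$, the formula $\gamma(x,y,a,b)=(\lambda x,\bar y,a,-b)$ defines an automorphism of $F$. It satisfies $\omega(\gamma(g),\gamma(h))=\overline{\omega(g,h)}$.

It follows that there is a representation of $D\otimes D$ on $\rL^2(D)$ in which $U_g\otimes U_h$ acts by $\xi\mapsto U_g\,\xi\,U_{\gamma(h)}^*$. Comparing dimensions, this identifies $D\otimes D$ with $B(\rL^2(D))$. The operator $U_g\otimes U_h$ maps the line $\C U_f$ onto $\C U_{gf\gamma(h)^{-1}}$. So we can take for $C$ the algebra of operators that are diagonal in the basis $(U_f)_{f\in F}$.
\end{proof}

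\begin{lemma}\label{lem.odd}
If $k$ is odd, the error basis $(F^k,D^{\otimes k})$ has no Lagrangian subgroup.
\end{lemma}

\begin{proof}
Suppose that $H<F^k$ is isotropic of order $d^k$. Let $T'$ be the image of $H$ in $T^k$ and put $H_p=H\cap E_p^k$. Comparing orders, $T'$ has dimension $k$ over $\Z/r\Z$, and $H_p$ has dimension $k$ over $\Z/p\Z$. The space $H_p$ is $T'$-invariant. Since $H$ is isotropic and $H_p$ is abelian, the unitaries $U_h$ with $h\in H_p$ commute. So the form $\sum_j[x_j,x'_j]$ vanishes on $H_p$.

Let $a_1,b_1,\dots,a_k,b_k$ be the coordinate functionals of $T^k$, restricted to $T'$. They span the dual of $T'$. View the $j$-th copy of $E_p$ as a representation of $T'$ over $\Z/p\Z$. It is trivial if $a_j=0$. Otherwise it is irreducible of dimension $2$, and after extension of scalars it is the sum of the characters $\alpha^{a_j}$ and $\alpha^{-a_j}$.

Partition $\{1,\dots,k\}$ according to the isomorphism class of these representations. Within one block, the functionals $a_j$ agree up to sign. A block of size $s$ gives an isotypic component of $E_p^k$ of dimension $2s$, on which the form is non-degenerate. Since $p\ne r$, the space $H_p$ is the direct sum of its intersections with the isotypic components. The intersection with this component has dimension at most $s$. As $\dim H_p=k$, equality holds for every block.

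If $a_j\ne0$ on the block, the intersection is a sum of irreducible representations of dimension $2$, so $s$ is even. There are thus at most $(k-1)/2$ such blocks. Hence $a_1,\dots,a_k$ span a space of dimension at most $(k-1)/2$. The same argument with $q$ in place of $p$ gives the same bound for $b_1,\dots,b_k$. This contradicts $\dim T'=k$.
\end{proof}

\section{Cartan subalgebras that are invariant under a compact group}\label{sec.compact}

Let $(G_i,D_i)_{i\in\N}$ be error bases, with $D_i\cong\M_{n_i}(\C)$ and $n_i>1$ for infinitely many $i$. Put $R=\overline{\bigotimes}_iD_i$ and $K=\prod_iG_i$, and define the continuous action
$$\sigma:K\act R,\qquad \sigma_k=\bigotimes_i\Ad U_{k_i}.$$

\begin{theorem}\label{thm.compact}
Assume that the orders of the groups $G_i$ are pairwise coprime. Let $B\subset R$ be a Cartan subalgebra such that $\sigma_k(B)\sim B$ for all $k\in K$. Then $G_i$ has a Lagrangian subgroup for all but finitely many $i$.
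\end{theorem}

We will show that a typical point of the spectrum of $B$ has an approximate stabilizer which is an honest subgroup. This step is a majority argument, of the kind used for approximate group actions in \cite{BC20}. We then use that the point defines a pure state.

\begin{proof}
Put $\delta=1/10$. Let $\cA\subset R$ be the C$^*$-algebra generated by the $D_i$. For a finite set $I\subset\N$, write $G_I=\prod_{i\in I}G_i$, $D_I=\bigotimes_{i\in I}D_i$ and $n_I=\prod_{i\in I}n_i$. For a finitely supported $g\in K$, write $U_g=\bigotimes_iU_{g_i}\in\cA$, so that $\sigma_g=\Ad U_g$.

\medskip
\textbf{Step 1.} \emph{There is an $m$ such that, for every $g$ in $G_\infty:=\bigoplus_{i>m}G_i$, there exists $v_g\in\cN_R(B)$ with $\norm{U_g-v_g}_2\le\delta/2$.}

Choose a $\norm{\cdot}_2$-dense sequence $(z_j)$ in $\cU(R)$. Let $Y_j$ be the set of $k\in K$ such that $\sigma_k(B)=wBw^*$ for some unitary $w$ with $\norm{w-z_j}_2<\delta/4$. These sets are analytic and cover $K$, so one of them has positive Haar measure. For this $j$, the set $Y_j^{-1}Y_j$ is a neighborhood of the identity by the Steinhaus--Weil theorem. It therefore contains $\prod_{i>m}G_i$ for some $m$.

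If $l,l'\in Y_j$ come with unitaries $w,w'$, then $\sigma_{l^{-1}l'}(B)=w''Bw''^*$, where $w''=\sigma_l^{-1}(w'w^*)$ satisfies $\norm{w''-1}_2<\delta/2$. For $g=l^{-1}l'\in G_\infty$ we can take $v_g=w''^*U_g$.

\medskip
\textbf{Step 2.} \emph{We choose an irreducible representation of $\cA$.}

Write $B=\rL^\infty(Y)$, where $Y$ carries the probability measure given by the trace. Disintegrate $\rL^2(R)=\int^\oplus_Y\cH_y\,dy$ with respect to the right action of $B$. For $x,x'\in R$ we have $\langle x(y),x'(y)\rangle=E_B(x'^*x)(y)$ almost everywhere. The left action of $\cA$ is decomposable. Its commutant is the right action of $R$, in which $B$ is maximal abelian. So $\cA$ acts irreducibly on $\cH_y$ for a.e.\ $y$.

If $v\in\cN_R(B)$, then $E_B(v)v^*$ commutes with $B$, hence equals $E_B(v)E_B(v)^*$. It follows that $\abs{E_B(v)}$ is a projection. So for a.e.\ $y$, any two of the unit vectors $v_g(y)$, $g\in G_\infty$, are proportional or orthogonal. By Step 1 and Fatou's lemma,
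$$\int_Y\liminf_{l\to\infty}\ \frac1{\abs{G_{(m,l]}}}\sum_{g\in G_{(m,l]}}\norm{U_g(y)-v_g(y)}^2\,dy\le\frac{\delta^2}4 .$$
Fix a point $y$ with the above properties at which the integrand is at most $\delta^2/4$. Put $\cH=\cH_y$, $\xi=1(y)$ and $\eta_g=v_g(y)$. From now on $\cA$ acts on $\cH$, and $U_g(y)=U_g\xi$.

Call $g\in G_\infty$ \emph{good} if $\norm{U_g\xi-\eta_g}\le\delta$. Call an interval $I=(m,l]$ \emph{admissible} if more than half of the elements of $G_I$ are good. By Markov's inequality, there are infinitely many admissible intervals.

\medskip
\textbf{Step 3.} \emph{We define the approximate stabilizer of $\xi$.}

For unit vectors put $\rho(\eta,\eta')=\min_{\lambda\in\T}\norm{\eta-\lambda\eta'}$. This is a unitarily invariant pseudometric. The function $\ell(h)=\rho(U_h\xi,\xi)$ on $G_\infty$ is symmetric and subadditive.

Given $h\in G_\infty$, take an admissible $I$ with $h\in G_I$. There is a $g\in G_I$ such that $g$ and $gh$ are both good. Then $\ell(h)=\rho(U_{gh}\xi,U_g\xi)$ lies within $2\delta$ of $\rho(\eta_{gh},\eta_g)$, which equals $0$ or $\sqrt2$. Since $4\delta<\sqrt2-2\delta$, the set
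$$H=\{h\in G_\infty\mid\ell(h)\le2\delta\}$$
is a subgroup. If $g,g'$ are good and $\eta_g,\eta_{g'}$ are proportional, then $\ell(g^{-1}g')\le2\delta$. Hence
\begin{equation}\label{eq.orth}
\eta_g\perp\eta_{g'}\quad\text{whenever $g,g'$ are good and }gH\ne g'H.
\end{equation}
By coprimality, each coordinate of an element of $H$ is a power of that element. So $H=\bigoplus_{i>m}H_i$, where $H_i=H\cap G_i$.

\medskip
\textbf{Step 4.} \emph{The subgroups $H_i$ are isotropic.}

Let $P$ be the rank one projection onto $\C\xi$. Let $S$ be the element of minimal Hilbert--Schmidt norm in the closed convex hull of $\{U_hPU_h^*\mid h\in H\}$. Then $S$ is positive, has trace at most $1$, and commutes with all $U_h$, $h\in H$. For $h\in H$ we have $\abs{\langle U_h\xi,\xi\rangle}\ge1-2\delta^2$. Therefore $\langle S\xi,\xi\rangle\ge0.96$.

So the largest eigenvalue of $S$ is at least $0.96$ and is simple. A corresponding unit eigenvector $\xi_0$ satisfies $U_h\xi_0=\chi(h)\xi_0$ for some $\chi:H\to\T$. Thus $h\mapsto\overline{\chi(h)}U_h$ is a homomorphism, and every $H_i$ is isotropic. Moreover $\langle U_hPU_h^*\xi_0,\xi_0\rangle=\abs{\langle\xi,\xi_0\rangle}^2$ for all $h\in H$, so that $\abs{\langle\xi,\xi_0\rangle}^2=\langle S\xi_0,\xi_0\rangle\ge0.96$.

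Let $e_i\in D_i$ be the projection \eqref{eq.proj} associated with $H_i$ and $\chi$. Its rank is $\nu_i=n_i/\abs{H_i}$. Put $e_I=\prod_{i\in I}e_i$ and $\nu_I=\prod_{i\in I}\nu_i$. Let $e\in B(\cH)$ be the decreasing limit of the projections $e_{(m,l]}$. Since $e\xi_0=\xi_0$, we get
\begin{equation}\label{eq.large}
\norm{e\xi}^2\ge0.96 .
\end{equation}
It remains to prove that $\nu_i=1$ for all but finitely many $i$.

\medskip
\textbf{Step 5.} \emph{Let $I$ be admissible and denote by $\Tr$ the non-normalized trace of $D_I$. Then}
\begin{equation}\label{eq.flat}
\langle c\xi,\xi\rangle\le2\delta^2+4\Tr(c)/\nu_I\quad\text{\emph{for all }}c\in D_I\text{\emph{ with }}0\le c\le1.
\end{equation}

Since $c=\int_0^11_{(t,1]}(c)\,dt$, we may assume that $c$ is a projection, of rank $s$. Write $\cH=\C^{n_I}\otimes\cH'$, with $D_I$ acting on the first factor. There is a subspace $\cH''\subset\cH'$ of dimension at most $s$ such that $c\xi\in\C^{n_I}\otimes\cH''$. Let $\Pi$ be the projection onto $\C^{n_I}\otimes\cH''$. It commutes with $D_I$ and has rank at most $n_Is$. For every good $g\in G_I$ we have
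$$\norm{c\xi}=\norm{c\,\Pi\xi}\le\norm{\Pi\xi}=\norm{\Pi U_g\xi}\le\delta+\norm{\Pi\eta_g}.$$

The subgroup $H\cap G_I$ has index $n_I\nu_I$ in $G_I$, and at least half of its cosets contain a good element. Choose one good element in each of these cosets. By \eqref{eq.orth}, the corresponding vectors $\eta_g$ are orthonormal. So the sum of the numbers $\norm{\Pi\eta_g}^2$ is at most $n_Is$, and one of them is at most $2s/\nu_I$. We get $\norm{c\xi}\le\delta+(2s/\nu_I)^{1/2}$, which implies \eqref{eq.flat}.

\medskip
\textbf{Step 6.} \emph{We conclude by comparing types.}

Assume that $\nu_i>1$ for infinitely many $i$. Then $\cC=\bigotimes_{i>m}e_iD_ie_i$ is an infinite-dimensional UHF algebra. Denote its trace by $\tau_\cC$. The algebra $\cC$ is represented on $e\cH$ by $c\mapsto ce$, for $c\in e_ID_Ie_I$ and $I=(m,l]$.

Let $Q\subset B(\cH)$ be the von Neumann algebra generated by the $D_i$ with $i>m$. Since $\cA$ acts irreducibly, $Q$ is the commutant of the matrix algebra generated by the $D_i$ with $i\le m$. So $Q$ is a type I factor. We have $e\in Q$, and $exe=(e_Ixe_I)e$ for $x\in D_I$. Hence $\cC$ generates the type I factor $eQe$.

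The GNS representation of $\tau_\cC$ generates a II$_1$ factor, so these two representations of $\cC$ are disjoint. By Kaplansky's density theorem, there are admissible intervals $I_j$ and positive contractions $c_j\in e_{I_j}D_{I_j}e_{I_j}$ such that $c_je\to e$ strongly and $\tau_\cC(c_j)\to0$. Note that $c_j$ commutes with $e$ and that $\tau_\cC(c_j)=\Tr(c_j)/\nu_{I_j}$. By \eqref{eq.large} and \eqref{eq.flat},
$$0.96\le\lim_j\langle c_je\xi,\xi\rangle\le\limsup_j\langle c_j\xi,\xi\rangle\le2\delta^2 .$$
This contradiction ends the proof.
\end{proof}

\section{Cartan subalgebras of skew crossed products}\label{sec.crossed}

In this section we fix the following data.
\begin{itemize}
\item A finite product $\Gamma$ of non-abelian free groups, and a free ergodic p.m.p.\ action $\Gamma\act(X,\mu)$.
\item A continuous action $\sigma:K\act R$ of a compact metrizable group on the hyperfinite II$_1$ factor.
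\item A measurable cocycle $c:\Gamma\times X\to K$.
\end{itemize}
Put $Z=\rL^\infty(X)$ and $N=Z\tens R=\rL^\infty(X,R)$. Define $\Gamma\act N$ by
\begin{equation}\label{eq.skew}
\alpha_g(f)(gx)=\sigma_{c(g,x)}(f(x)),
\end{equation}
and put $M=N\rtimes\Gamma$. By freeness, $Z'\cap M=N$ and $N'\cap M=Z$. By ergodicity, $M$ is a II$_1$ factor.

\begin{theorem}\label{thm.reduction}
Assume that the following two conditions hold.
\begin{enumerate}
\item[(i)] There is a subgroup $\Gamma_0<\Gamma$ that acts on $X$ with spectral gap and on which $c$ is trivial.
\item[(ii)] There is an $a\in\Gamma$ such that $c(a,\cdot)$ maps $\mu$ to the Haar measure of $K$.
\end{enumerate}
Then $M$ has a Cartan subalgebra if and only if $R$ has a Cartan subalgebra $B$ with $\sigma_k(B)\sim B$ for all $k\in K$.
\end{theorem}

We need two lemmas. The first describes Cartan subalgebras of $M$ as measurable fields. For trivial cocycles, such a description is due to Spaas \cite{Sp17}.

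\begin{lemma}\label{lem.field}
If $M$ has a Cartan subalgebra, there is a measurable field $(A_x)_{x\in X}$ of Cartan subalgebras of $R$ such that $A_{gx}\sim\sigma_{c(g,x)}(A_x)$ for all $g\in\Gamma$ and a.e.\ $x\in X$.
\end{lemma}

\begin{proof}
Let $A_1\subset M$ be a Cartan subalgebra. We first produce a Cartan subalgebra of $M$ that is contained in $N$. By Lemma \ref{lem.product} and fact (b), $Z\prec A_1$. Take projections $p\in Z$, $q\in A_1$, a homomorphism $\psi:Zp\to A_1q$ and a non-zero partial isometry $v\in pMq$ with $zv=v\psi(z)$ for $z\in Zp$.

The projection $v^*v$ belongs to $\psi(Zp)'\cap qMq$, in which $A_1q$ is maximal abelian. By fact (c), we may assume that $v^*v\in A_1$. Put $e=vv^*$. Then $A_0=vA_1v^*$ is a Cartan subalgebra of $eMe$. It commutes with $Z$, so $e\in N$ and $A_0\subset eNe$.

Choose integers $s,t$ and a set $X_0\subset X$ of measure $1/t$ such that $E_Z(e)\ge\frac1s1_{X_0}$. As $N$ is of type II$_1$, the projection $e$ has a subprojection $e_0$ with $E_Z(e_0)=\frac1s1_{X_0}$. By fact (c), we may take $e_0\in A_0$. There are partial isometries $w_1,\dots,w_s\in N$ with $w_i^*w_i=e_0$ and $\sum_iw_iw_i^*=1_{X_0}$. By ergodicity, there are elements $\phi_1,\dots,\phi_t$ of the full group of $\Gamma\act X$ such that the sets $\phi_j(X_0)$ partition $X$. The corresponding unitaries $u_{\phi_j}\in M$ normalize $N$. So
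$$A=\bigoplus_{i,j}u_{\phi_j}w_iA_0w_i^*u_{\phi_j}^*$$
is contained in $N$. It is a Cartan subalgebra of $M$, being an amplification of $A_0e_0\subset e_0Me_0$.

Since $A$ is maximal abelian and commutes with $Z$, we have $Z\subset A\subset N$. Write $A=\int^\oplus_XA_x\,d\mu(x)$. By fact (d), $A$ is a Cartan subalgebra of $N$. So almost every $A_x$ is maximal abelian in $R$. It is also regular, because countably many unitaries in $\cN_N(A)$ generate $N$.

Fix $g\in\Gamma$. For $u\in\cN_M(A)$, the element $y=E_N(uu_g^*)$ satisfies
$$(ubu^*)\,y=y\,\alpha_g(b)\quad\text{for all }b\in A.$$
Let $u$ run through a countable subgroup of $\cN_M(A)$ that generates $M$. The corresponding elements $y$ span a dense subspace of $\rL^2(N)$. So for a.e.\ $x$, one of them has $y(x)\ne0$. The closure of $y(x)\,\alpha_g(A)_x$ is then a non-zero $A_x$-$\alpha_g(A)_x$-bimodule that is singly generated on the right. By fact (a), $A_x\sim\alpha_g(A)_x$. Since $\alpha_g(A)_{gx}=\sigma_{c(g,x)}(A_x)$, the lemma follows.
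\end{proof}

Ergodicity alone does not force an invariant field of conjugacy classes to be constant, because unitary conjugacy of Cartan subalgebras is not a smooth equivalence relation \cite{SV11}, \cite{Sp17}. Spectral gap does. To see this we use Powers' criterion \cite{Pw67}, which compares states on a UHF algebra through their tails.

\begin{lemma}\label{lem.gap}
Let $\Gamma_0\act(X,\mu)$ have spectral gap. Let $(A_x)$ be a measurable field of Cartan subalgebras of $R$ with $A_{gx}\sim A_x$ for all $g\in\Gamma_0$ and a.e.\ $x$. Then $A_x\sim A_y$ for a.e.\ $(x,y)\in X\times X$.
\end{lemma}

\begin{proof}
Let $R_1\subset R_2\subset\cdots$ be unital matrix subalgebras that generate $R$. Put $\cP_l=R_l\otimes R_l\op$ and let $\cP$ be the C$^*$-inductive limit of the $\cP_l$. For a Cartan subalgebra $B\subset R$, the algebra $\cP$ acts on $\cH_B=\rL^2(\langle R,e_B\rangle)$ by left and right multiplication. The cyclic unit vector $e_B$ defines the state
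$$\varphi_B(r\otimes s\op)=\tau(E_B(r)s).$$
Let $d_l(B,B')$ be the norm of the restriction of $\varphi_B-\varphi_{B'}$ to $\cP_l'\cap\cP$. This is non-increasing in $l$. We make two observations.

First, if $B'=wBw^*$, then $d_l(B,B')\to0$. Indeed, $\varphi_{B'}$ is the vector state of $we_Bw^*\in\cH_B$. For $w_0\in\cU(R_l)$, the vector state of $w_0e_Bw_0^*$ agrees with $\varphi_B$ on $\cP_l'\cap\cP$. The two vectors are at distance at most $2\norm{w-w_0}_2$. So $d_l(B,B')\le4\norm{w-w_0}_2$, and the right side can be made arbitrarily small for large $l$.

Second, if $d_l(B,B')<2$ for some $l$, then $B\sim B'$. Indeed, the representations of $\cP_l'\cap\cP$ on $\cH_B$ and $\cH_{B'}$ are then not disjoint. Since $\cP=\cP_l\otimes(\cP_l'\cap\cP)$ and $\cP_l$ is a full matrix algebra, the representations of $\cP$ are not disjoint either. So there is a non-zero bounded $R$-bimodular map $\cH_B\to\cH_{B'}$. It sends $e_B$ to a non-zero $B$-central vector. Thus $B\prec B'$, and fact (a) applies.

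Now fix $l<l'$. Let $\rho(x)$ be the density matrix of $\varphi_{A_x}$ on the matrix algebra $\cP_l'\cap\cP_{l'}$. View $\zeta(x)=\rho(x)^{1/2}$ as a Hilbert--Schmidt operator. By the Powers--St{\o}rmer inequalities \cite{PS70},
$$\norm{\zeta(x)-\zeta(y)}_2^2\le\norm{\rho(x)-\rho(y)}_1\le2\norm{\zeta(x)-\zeta(y)}_2 .$$
Apply \eqref{eq.gap} to $\zeta$ and let $l'\to\infty$. By monotone convergence,
$$\iint d_l(A_x,A_y)^2\,d\mu(x)\,d\mu(y)\le4\kappa\sum_{g\in S}\int d_l(A_{gx},A_x)\,d\mu(x).$$
By the first observation and dominated convergence, the right side tends to $0$ as $l\to\infty$. So $d_l(A_x,A_y)$ decreases to $0$ for a.e.\ $(x,y)$, and the second observation ends the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.reduction}]
Assume that $M$ has a Cartan subalgebra, and take $(A_x)$ as in Lemma \ref{lem.field}. By (i) and Lemma \ref{lem.gap}, there is a Cartan subalgebra $B\subset R$ with $A_x\sim B$ for a.e.\ $x$. Then
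$$\sigma_{c(a,x)}(B)\sim\sigma_{c(a,x)}(A_x)\sim A_{ax}\sim B\quad\text{for a.e.\ }x.$$
The set $\{k\in K\mid\sigma_k(B)\sim B\}$ is an analytic subgroup of $K$. By (ii) it has full Haar measure, so it equals $K$.

Conversely, let $B$ be as in the statement. By measurable selection, there is a universally measurable map $k\mapsto w_k\in\cU(R)$ with $\sigma_k(B)=w_kBw_k^*$. The algebra $A=Z\tens B$ is maximal abelian in $N=Z'\cap M$, hence in $M$. Its normalizer generates a von Neumann algebra containing $N$. For $g\in\Gamma$, define $W_g\in\cU(N)$ by $W_g(gx)=w_{c(g,x)}$. Then $W_g^*u_g$ normalizes $A$. So $A$ is a Cartan subalgebra of $M$.
\end{proof}

\section{Proof of the main result}\label{sec.proof}

By Dirichlet's theorem, we can choose pairwise disjoint triples $(p_i,q_i,r_i)$, $i\in\N$, of distinct odd primes such that $r_i$ divides $p_i+1$ and $q_i+1$. Let $(F_i,D_i)$ be the corresponding error bases from Section \ref{sec.finite}. The groups $F_i$ have pairwise coprime orders. For an infinite set $J\subset\N$, put
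$$R_J=\overline{\bigotimes_{i\in J}}\,D_i,\qquad K_J=\prod_{i\in J}F_i,$$
and let $\sigma:K_J\act R_J$ be the product action. This action is ergodic.

Let $a_0,a_1,a_2$ be free generators of $\F_3$, and put $\F_2=\langle a_1,a_2\rangle$. Consider the Bernoulli action $\F_3\act X_J=K_J^{\F_3}$, where $K_J$ carries its Haar measure. It is free and ergodic, and its restriction to $\F_2$ has spectral gap. Since $\F_3$ is free, there is a unique cocycle $c:\F_3\times X_J\to K_J$ with
$$c(a_0,x)=x_1,\qquad c(a_1,x)=c(a_2,x)=1,$$
where $x_1$ is the coordinate of $x$ at the identity of $\F_3$. Using the action \eqref{eq.skew}, we define
$$M_J=\bigl(\rL^\infty(X_J)\tens R_J\bigr)\rtimes\F_3 .$$
Note that $\Ad u_{a_0}$ acts on $R_J$ as the coaction $\Delta$, with its first leg placed in one Bernoulli coordinate.

\begin{lemma}\label{lem.full}
The II$_1$ factor $M_J$ is full.
\end{lemma}

\begin{proof}
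Put $N=\rL^\infty(X_J)\tens R_J$ and let $(y_n)$ be a bounded central sequence in $M_J$. The functions $g\mapsto\norm{E_N(y_nu_g^*)}_2$ form a bounded sequence in $\ell^2(\F_3\setminus\{1\})$ that is asymptotically invariant under conjugation. The conjugation representation of $\F_3$ on this space has no almost invariant unit vectors. So $\norm{y_n-E_N(y_n)}_2\to0$.

The group $\F_2$ acts trivially on $R_J$ and with spectral gap on $X_J$. By \eqref{eq.gap}, we get $\norm{y_n-b_n}_2\to0$, where $b_n=E_{R_J}(y_n)$. By ergodicity of $\sigma$,
$$2\norm{b_n-\tau(b_n)}_2^2=\int_{K_J}\norm{\sigma_k(b_n)-b_n}_2^2\,dk=\norm{u_{a_0}b_nu_{a_0}^*-b_n}_2^2\to0 .$$
Hence $(y_n)$ is trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
(1) Let $k_i$ be the number of $j\in\{1,\dots,k\}$ with $i\in J_j$. Then $J_1\triangle\cdots\triangle J_k$ is the set of $i$ for which $k_i$ is odd. The factor $M=M_{J_1}\tens\cdots\tens M_{J_k}$ has the form studied in Section \ref{sec.crossed}, with
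$$\Gamma=(\F_3)^k,\qquad X=\prod_jX_{J_j},\qquad R=\overline{\bigotimes_i}\,D_i^{\otimes k_i},\qquad K=\prod_iF_i^{k_i},$$
and with the product cocycle. Conditions (i) and (ii) of Theorem \ref{thm.reduction} hold for $\Gamma_0=(\F_2)^k$ and $a=(a_0,\dots,a_0)$.

Suppose that $M$ has a Cartan subalgebra. By Theorem \ref{thm.reduction}, $R$ has a Cartan subalgebra whose unitary conjugacy class is $K$-invariant. The groups $F_i^{k_i}$ have pairwise coprime orders. By Theorem \ref{thm.compact}, all but finitely many of them have a Lagrangian subgroup. By Lemma \ref{lem.odd}, only finitely many $k_i$ are odd.

Conversely, suppose that the set $I$ of those $i$ for which $k_i$ is odd is finite. For $i\notin I$, group the $k_i$ copies of $D_i$ in pairs. Lemma \ref{lem.left-right} gives an $F_i^{k_i}$-invariant maximal abelian subalgebra $C_i\subset D_i^{\otimes k_i}$. For $i\in I$, let $C_i\subset D_i^{\otimes k_i}$ be any maximal abelian subalgebra. Then $B=\overline{\bigotimes}_iC_i$ is a Cartan subalgebra of $R$. For $g\in K$ we have $\sigma_g(B)=wBw^*$, where $w=\bigotimes_{i\in I}U_{g_i}$. By Theorem \ref{thm.reduction}, $M$ has a Cartan subalgebra.

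(2) Since $R_J$ is the hyperfinite II$_1$ factor, it suffices to consider
$$M_J\tens R_J=\bigl(\rL^\infty(X_J)\tens R_J\tens R_J\bigr)\rtimes\F_3 .$$
This is again of the form studied in Section \ref{sec.crossed}, with $K_J$ acting on $R_J\tens R_J$ by $\sigma\otimes\id$. Let $C_i\subset D_i\otimes D_i$ be given by Lemma \ref{lem.left-right}. It is normalized by all $U_g\otimes1$. So $\overline{\bigotimes}_{i\in J}C_i$ is a $K_J$-invariant Cartan subalgebra of $R_J\tens R_J$, and Theorem \ref{thm.reduction} applies.

Together with Lemma \ref{lem.full}, this proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.main}]
(1) By Theorem \ref{thm.main}, every $M_J$ has the stated properties. If $M_J$ and $M_{J'}$ are stably isomorphic, then $M_J\tens M_{J'}$ is an amplification of $M_J\tens M_J$. It therefore has a Cartan subalgebra, and $J\triangle J'$ is finite. There are continuum many infinite subsets of $\N$ modulo finite symmetric difference.

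(2) Partition $\N$ into infinite sets $I_j$, $j\in\Z/n\Z$, and put $J_j=I_j\cup I_{j+1}$. Every integer lies in exactly two of the sets $J_j$. So the tensor product of all the $M_{J_j}$ has a Cartan subalgebra. If $S\subset\Z/n\Z$ is non-empty and proper, there is a $j\in S$ with $j-1\notin S$. The symmetric difference of the sets $J_s$, $s\in S$, then contains $I_j$. So $\overline{\bigotimes}_{s\in S}M_{J_s}$ has no Cartan subalgebra.
\end{proof}

\end{document}
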